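\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{The Approximation Threshold of Boolean Max $k$-CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a $(k+1)/2^k$ approximation algorithm for Boolean Max $k$-CSP for every $k\ge3$. The best previous guarantees for general $k$ were $(k-O(\log k))/2^k$~\cite{Mak} and, for $k\ge10$, $k/2^k$~\cite{Bakshi}. For every odd $k$, our ratio equals the Unique Games hardness bound of De and Mossel~\cite{DeMossel}. For every even $k\ge4$, we show that their bound $(k+2)/2^k$ is not tight, and we prove matching algorithmic and hardness bounds of $(k+2-3/k+O(k^{-2}))/2^k$. For any fixed alphabet size $q$, we show that the threshold is $((q-1)k+O_q(1))/q^k$.
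\end{abstract}

\section{Introduction}

A random assignment is a $1/2^k$ approximation for Boolean Max $k$-CSP. The numerator was raised to $\Omega(k/\log k)$ by Hast~\cite{Hast}, to $0.44k$ by Charikar, Makarychev, and Makarychev~\cite{CMM}, and to $(0.626612-o(1))k$ by Makarychev and Makarychev~\cite{MM}. Two recent papers, both based on work of Mulgund~\cite{Mulgund1}, reached the leading constant $1$ conjectured in~\cite{MMSurvey}. Makarychev~\cite{Mak} obtained the numerator $k-O(\log k)$, and Bakshi~\cite{Bakshi} obtained $k$ for $k\ge10$.

In the other direction, De and Mossel~\cite{DeMossel}, refining a result of Austrin and Mossel~\cite{AM}, proved that it is Unique Games hard (UG-hard) to beat $(k+1)/2^k$ for odd $k$ and $(k+2)/2^k$ for even $k$. When $k+1$ is a power of two, Chan~\cite{Chan} proved the same bound as an NP-hardness result. A proof of the Unique Games Conjecture has recently been announced~\cite{UGT}. We do not rely on it, and we state our negative results as UG-hardness.

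Let $\alpha_k$ be the supremum of the ratios that randomized polynomial-time algorithms achieve for Boolean Max $k$-CSP. We prove that
\begin{align*}
&2^k\alpha_k=k+1 &&\text{for every odd }k\ge3,\\
&k+1<2^k\alpha_k<k+2 &&\text{for every even }k\ge4,\\
&2^k\alpha_k=k+2-\frac3k+O\left(\frac1{k^2}\right) &&\text{for even }k\to\infty.
\end{align*}
The lower bounds (Theorem~\ref{thm:main}) are unconditional. The upper bounds assume the Unique Games Conjecture and $NP\not\subseteq BPP$. They come from~\cite{DeMossel} for odd $k$ and from Theorem~\ref{thm:hard} for even $k$. We do not find the exact value of $\alpha_k$ for an individual even $k$. For alphabets of fixed size $q$, Theorem~\ref{thm:q} replaces the guarantee $\Omega(qk/q^k)$ of~\cite{MM} by the asymptotically optimal $((q-1)k-O_q(1))/q^k$.

\medskip
\noindent\textbf{Overview.}
We round the SDP vector that represents ``true'' in the same way as the vectors of the variables. A clause then asks that $k+1$ signs agree, and this is the source of the numerator $k+1$. A second theorem of Mulgund~\cite{Mulgund2} reduces the analysis of hyperplane rounding to equally correlated Gaussians. We show that their orthant probability lies above its tangent line at correlation zero, and we mix in a random assignment to give this line the right slope.

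When $k$ is even, a sum of $k+1$ signs cannot vanish. We add this fact to the SDP and switch to a truncated linear rounding function. An entropy argument shows that only clauses with nearly orthogonal vectors can fall short of the ratio $(k+2)/2^k$. For such a clause the relative loss is at most
\[
\frac{3-(\lambda-2)^2}{k^2}+O(k^{-3}),
\]
where $\lambda$ is the top eigenvalue of its Gram matrix. We then build an integrality gap from configurations with $\lambda\approx2$. Neither of these two arguments uses Mulgund's theorems.

\medskip
\noindent\textbf{Related work:}
The ratio $1/2$ for $k=3$ is due to Zwick~\cite{Zwick}. For $k=4$, Guruswami, Lewin, Sudan, and Trevisan~\cite{GLST} report a ratio of $0.33$, which we do not claim to improve. For $k=2$, see~\cite{BHPZ}. A vector for ``true'' is used already by Goemans and Williamson~\cite{GW}, and all-equal constraints are used in~\cite{CMM}. We take the mixture with a random assignment and the conditioning on the common Gaussian component from~\cite{MM,Mak}. A tangent line argument with the parameter $\pi/k$ appears in~\cite{Bakshi}; the rounding of that paper, applied to our $k+1$ vectors, would also give $(k+1)/2^k$ for $k\ge9$. Truncated linear rounding is due to Feige and Langberg~\cite{FL}, and our parity constraint is a variant of the clique inequalities for the cut polytope~\cite{DL}.

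\section{The algorithm}

Fix $k\ge3$ and put $n=k+1$. We are given variables $x_u\in\{\pm1\}$ and constraints on at most $k$ variables each, and we want to satisfy as many constraints as possible. Nonnegative weights on the constraints require no changes. Extend each constraint to exactly $k$ distinct variables and split it into one conjunction per accepting assignment~\cite{Trevisan}. No assignment changes its value. So the instance is a collection $\calC$ of clauses, where a clause $C$ requires $x_u=b^C_u$ for the $k$ variables $u\in\supp(C)$.

We add an index $0$ shared by all clauses, and set $b_0^C=1$ and $\supp_0(C)=\supp(C)\cup\{0\}$. The SDP has a unit vector $v_u$ for every index $u$, including $0$, and a vector $z_C$ for every clause:
\begin{align*}
\text{maximize }\quad&\sum_{C\in\calC}\|z_C\|^2\\
\text{subject to }\quad&\langle b^C_uv_u,z_C\rangle=\|z_C\|^2 &&\text{for all $C$ and }u\in\supp_0(C),\\
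&\Big\|\sum_{u\in\supp_0(C)}(b_u^Cv_u-z_C)\Big\|^2\ge1-\|z_C\|^2 &&\text{for all $C$, if $k$ is even.}
\end{align*}
Given an assignment, take $v_u=x_uv_0$, and take $z_C=v_0$ for satisfied clauses and $z_C=0$ for the others. The last constraint reads $0\ge0$ for a satisfied clause. For any other clause it holds because a sum of an odd number of signs is nonzero. Hence $SDP\ge OPT$. We ignore the arbitrarily small loss caused by finite precision, which does not affect $\alpha_k$.

\paragraph{Rounding procedure}
Let $f:\R\to[-1,1]$ be an odd function. To round with $f$, sample a standard Gaussian vector $g$. Then, independently for every index $u$ including $0$, sample a sign $y_u$ with mean $f(\langle v_u,g\rangle)$. Output $x_u=y_0y_u$. We use two versions.
\begin{itemize}
\item \emph{Mixed rounding} takes $f=\sgn$ with probability $\pi/n$, and $f=0$ otherwise.
\item \emph{Linear rounding} takes $f(x)=\sqrt w\,x$ truncated to $[-\frac12,\frac12]$, where $w=2/k$.
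\end{itemize}

We write $\one$ for the all-ones vector and $J=\one\one^\top$. The analysis of mixed rounding needs the following result~\cite[Theorem~1.1]{Mulgund2}. A different proof is given in~\cite[Corollary~4.1]{JLTW}.

\begin{theorem}[Mulgund]\label{thm:mulgund}
Let $G$ be an $n\times n$ correlation matrix, and let $\Delta=(nI-J)/(n-1)$. If $X\sim\calN(0,G)$ and $X'\sim\calN(0,\Delta)$, then
\[
\Pr\big(\max_iX_i\le t\big)\ge\Pr\big(\max_iX'_i\le t\big)\qquad\text{for every }t\in\R.
\]
The inequality is strict if $t>0$ and $G\ne\Delta$.
\end{theorem}

\section{Analysis of one clause}

Consider one clause $C$. Rename its $n$ vectors $b_u^Cv_u$ as $v_1,\dots,v_n$, and let $\Sigma$ be their Gram matrix. Put $z=z_C$ and $s=\|z\|^2$. The vectors $v_i-z$ are orthogonal to $z$, so their Gram matrix is $K=\Sigma-sJ$. The SDP constraints give
\begin{equation}\label{eq:feasible}
K\succeq0\qquad\text{and, for even $k$,}\qquad \tau:=\one^\top K\one\ge1-s.
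\end{equation}
The clause is satisfied when the $n$ signs $b_u^Cy_u$ are all $1$ or all $-1$. These two events have the same probability because $f$ is odd. Therefore
\begin{equation}\label{eq:Phi}
\Pr(C\text{ is satisfied})=2^{-k}\Phi_f(\Sigma),\qquad\text{where }\ \Phi_f(\Sigma)=\Exp_{\xi\sim\calN(0,\Sigma)}\prod_i\big(1+f(\xi_i)\big).
\end{equation}

\subsection{Mixed rounding}

\begin{claim}\label{claim:mixed}
For every $k\ge3$,
\[
1-\frac\pi n+\frac\pi n\,\Phi_{\sgn}(\Sigma)\ge ns.
\]
Equality is possible only if $s=1/n$ and $\Sigma=I$.
\end{claim}

\begin{proof}
Let $Q_r(\rho)$ be $2^r$ times the probability that $r$ standard Gaussians with all correlations equal to $\rho$ are nonpositive. By symmetry, $\Phi_{\sgn}(\Sigma)=2^n\Pr(\max_i\xi_i\le0)$. If $s<1$, write $\xi=\sqrt s\,Z\one+\sqrt{1-s}\,X$ with independent $Z\sim\calN(0,1)$ and $X\sim\calN(0,G)$, where $G=K/(1-s)$. Condition on $Z$ and use Theorem~\ref{thm:mulgund} to replace $G$ by $\Delta$. The off-diagonal entries of $sJ+(1-s)\Delta$ all equal $(ns-1)/(n-1)$, so
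\begin{equation}\label{eq:equi}
\Phi_{\sgn}(\Sigma)\ge Q_n\left(\frac{ns-1}{n-1}\right).
\end{equation}
This also holds for $s=1$, since then $\Sigma=J$.

Conditioning on two of the equally correlated Gaussians leaves correlation $\rho'=\rho/(1+2\rho)$ among the others. Plackett's formula~\cite{Plackett} for the derivative of an orthant probability thus gives
\[
Q_n'(\rho)=\frac{n(n-1)}{\pi}\cdot\frac{Q_{n-2}(\rho')}{\sqrt{1-\rho^2}}\qquad\text{for }-\frac1{n-1}<\rho<1.
\]
By Slepian's inequality~\cite{Slepian}, an orthant probability is nondecreasing in each correlation. For $\rho>0$ we get $Q_{n-2}(\rho')\ge1>\sqrt{1-\rho^2}$. For $\rho<0$ we have $\rho'\le\rho$ and $|\rho|\le1/3$. Raising one correlation to $\rho$ and the others to $0$ gives
\[
Q_{n-2}(\rho')\le Q_2(\rho)=1+\frac2\pi\arcsin\rho\le1-\frac2\pi|\rho|<1-\rho^2<\sqrt{1-\rho^2}.
\]
So $Q_n'(\rho)-n(n-1)/\pi$ has the sign of $\rho$. Since $Q_n$ is continuous and $Q_n(0)=1$, we obtain $Q_n(\rho)\ge1+n(n-1)\rho/\pi$ on $[-1/(n-1),1]$, with equality only at $\rho=0$. Together with~\eqref{eq:equi}, this proves the inequality. Equality forces $s=1/n$. By the strict part of Theorem~\ref{thm:mulgund} it also forces $G=\Delta$, that is, $\Sigma=I$.
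\end{proof}

\subsection{Linear rounding}

In this subsection $k$ is even and sufficiently large, and $f$ is the truncated linear function with $w=2/k=2/(n-1)$. Put
\[
t=ns,\qquad y=(n+1)s,\qquad A=\Sigma-I,\qquad F=\|A\|_{\mathrm F}.
\]
Let $\lambda$ be the largest eigenvalue of $\Sigma$, so that $1\le\lambda\le1+F$. The ratio $(k+2)/2^k$ corresponds to the inequality $\Phi_f(\Sigma)\ge y$. We first restrict the clauses for which it can fail.

\begin{claim}\label{claim:local}
If $\Phi_f(\Sigma)\le y$, then $t=1+O(1/n)$, $\tau=1+O(1/n)$, and $F=O(1)$.
\end{claim}

\begin{proof}
Let $\psi=\log(1+f)$. Change the law of $g$ to $\calN(h,M)$ and apply Jensen's inequality. For every vector $h$ and every $M\succ0$, this gives
\begin{equation}\label{eq:jensen}
\log\Phi_f(\Sigma)\ge\sum_i\Exp_{g\sim\calN(h,M)}\psi(\langle v_i,g\rangle)-\frac12\|h\|^2+\frac12\tr(I-M)+\frac12\log\det M.
\end{equation}

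First take $M=I$ and $h=\sqrt w\,nz/6$. We have $\psi(x)\ge f(x)-f(x)^2\ge\sqrt w\,x-wx^2$ for all $x$. Since $wt\le wn\le5/2$,
\[
\log\Phi_f(\Sigma)\ge nw\left(\frac t6-1-\frac{wt^2}{36}-\frac t{72}\right)\ge nw\left(\frac t{12}-1\right).
\]
For $t\ge50$ this is at least $t/6-2>\log(2t)\ge\log y$, contrary to the hypothesis. Hence $t<50$. Also $y\ge\Phi_f(\Sigma)>0$.

Next, let $V$ be the matrix with rows $v_i$, and take
\[
M=(I+wV^\top V)^{-1},\qquad h=\sqrt w\,(nz+e),\qquad\text{where }\ e=\sqrt{\frac{1-s}\tau}\,\sum_i(v_i-z).
\]
Then $e\perp z$, $\|e\|^2=1-s$, and $\|h\|^2=w(nt+1-s)$. The mean of $\langle v_i,g\rangle$ is $\sqrt w\,a_i$, where $a_i=t+\langle v_i,e\rangle=O(1)$. Let $\kappa=\sqrt{(1-s)\tau}-(1-s)$, which is nonnegative by~\eqref{eq:feasible}. Using $\sum_i\langle v_i,e\rangle^2\le\lambda$ and $y-t=O(1/n)$, we get
\begin{equation}\label{eq:means}
\sum_ia_i=nt+1-s+\kappa,\qquad \sum_i(a_i-1)^2\le 4n(y-1)^2+2F+O(1).
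\end{equation}
The variance of $\langle v_i,g\rangle$ is $\sigma_i^2=v_i^\top Mv_i\le1$. From $I-M=wV^\top VM\preceq wV^\top V$ we get
\begin{equation}\label{eq:vars}
\tr(I-M)=w\sum_i\sigma_i^2,\qquad\sum_i(1-\sigma_i^2)\le w\|\Sigma\|_{\mathrm F}^2=w(n+F^2).
\end{equation}
On the whole real line, $\psi(x)$ differs by $O(w^3x^6)$ from the degree five Taylor polynomial of $\log(1+\sqrt w\,x)$. Taking Gaussian moments,
\begin{align}
\Exp\,\psi(\langle v_i,g\rangle)&=wa_i-\frac{w\sigma_i^2}2+w^2\left(a_i\sigma_i^2-\frac{a_i^2}2-\frac{3\sigma_i^4}4\right)+O(w^3)\notag\\
&=wa_i-\frac{w\sigma_i^2}2-\frac{w^2}4-\frac{w^2}2(a_i-1)^2+O\big(w^3+w^2(1-\sigma_i^2)\big).\label{eq:psi}
\end{align}
The eigenvalues $\lambda_j$ of $\Sigma$ lie in $[0,n]$ and satisfy $\sum_j(\lambda_j-1)=0$ and $\sum_j(\lambda_j-1)^2=F^2$. On $[0,n]$, the second derivative of $\log(1+wx)$ is at most $-w^2/16$. Expanding at $x=1$,
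\begin{equation}\label{eq:det}
\frac12\log\det M=-\frac12\sum_j\log(1+w\lambda_j)\ge-\frac{nw}2+\frac{nw^2}4+\frac{w^2F^2}{64}-O(w^2).
\end{equation}
Substitute \eqref{eq:means}--\eqref{eq:det} into~\eqref{eq:jensen}. Since $\frac w2(nt+1-s-n)=y-1$, the result is
\[
\log\Phi_f(\Sigma)\ge y-1+w\kappa+\frac{w^2F^2}{64}-O\big(w(y-1)^2+w^2(1+F)+w^3F^2\big).
\]
On the other hand, $\log\Phi_f(\Sigma)\le\log y\le y-1-\Omega((y-1)^2)$, because $y\le100$. For large $n$, the two bounds imply $(y-1)^2+w\kappa+w^2F^2=O(w^2)$. Thus $y-1$ and $\kappa$ are $O(1/n)$, and $F=O(1)$. The claim follows.
\end{proof}

For the remaining clauses we expand the product in~\eqref{eq:Phi}. Let $m_j$ be the sum, over all matchings with $j$ edges on $\{1,\dots,n\}$, of the product of the entries of $A$ on the edges. Sorting pairs of edges by the number of their common vertices gives
\begin{equation}\label{eq:m2}
2m_1=\one^\top A\one,\qquad 2m_2=m_1^2-\|A\one\|^2+\frac12F^2.
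\end{equation}

\begin{claim}\label{claim:matchings}
If $F$, $\|A\one\|$, and $|\one^\top A\one|$ are at most a constant $N$, then $\sum_{j\ge3}w^j|m_j|=O_N(n^{-3})$.
\end{claim}

\begin{proof}
The number $2^jj!\,m_j$ is the sum of $A_{i_1i_2}\cdots A_{i_{2j-1}i_{2j}}$ over distinct indices $i_1,\dots,i_{2j}$. The indicator that the indices are distinct is the determinant of the $0$--$1$ matrix whose $(a,b)$ entry records whether $i_a=i_b$. Expanding the determinant writes $2^jj!\,m_j$ as a signed sum of $(2j)!$ terms of the form
\[
\sum_{\phi:V(H)\to[n]}\ \prod_{ab\in E(H)}A_{\phi(a)\phi(b)},
\]
where $H$ is a multigraph with $j$ edges and no isolated vertices.

We bound each term by $N^j$. It vanishes if $H$ has a loop. Otherwise, first sum over the vertices of degree one. Each edge now contributes an entry of $A$, an entry of $A\one$, or the number $\one^\top A\one$, and every remaining index occurs in at least two factors. For two or more vectors $p_l$ we have $\sum_i\prod_l|p_l(i)|\le\prod_l\|p_l\|$. Applying this to one index at a time bounds the term by the product of the Euclidean norms of its $j$ factors, which is at most $N^j$.

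Hence $|m_j|\le(2j-1)!!\,N^j\le(jN)^j$, and the range $3\le j\le\sqrt n$ contributes $O_N(n^{-3})$. For $j>\sqrt n$ we use $|m_j|\le(\sum_{a<b}|A_{ab}|)^j/j!\le(nN)^j/j!$. That range contributes at most $\sum_{j>\sqrt n}(3N)^j/j!=O_N(n^{-3})$.
\end{proof}

\begin{claim}\label{claim:linear}
For every clause, $\Phi_f(\Sigma)\ge\big(k+2-3/k-O(k^{-2})\big)s$.
\end{claim}

\begin{proof}
We may assume that $\Phi_f(\Sigma)\le y$, so Claim~\ref{claim:local} applies. In particular, $\lambda=O(1)$ and $\one^\top A\one=nt+\tau-n=O(1)$. Since $A\one=K\one+(t-1)\one$ and $0\preceq K\preceq\lambda I$,
\begin{equation}\label{eq:rows}
\|A\one\|^2=\|K\one\|^2+2(t-1)\tau+n(t-1)^2\le\lambda\tau+O(1/n)=\lambda+O(1/n).
\end{equation}

We next remove the truncation. The products $\prod_i(1+f(\xi_i))$ and $\prod_i(1+\sqrt w\,\xi_i)$ agree outside an event of probability at most $2ne^{-1/(8w)}=e^{-\Omega(n)}$. Both are bounded in absolute value by $\exp(\sqrt w\sum_i|\xi_i|)$. The exponent has mean $O(\sqrt n)$, and as a function of $g$ it has Lipschitz constant at most $\sqrt{wn\lambda}=O(1)$. By Gaussian concentration, both products have second moment at most $e^{O(\sqrt n)}$. By Cauchy--Schwarz, their expectations differ by $e^{-\Omega(n)}$.

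Wick's formula says that $\Exp\prod_i(1+\sqrt w\,\xi_i)=\sum_{j\ge0}w^jm_j$. So Claim~\ref{claim:matchings} gives
\[
\Phi_f(\Sigma)=1+wm_1+w^2m_2+O(n^{-3}).
\]
By the constraint $\tau\ge1-s$,
\[
1+wm_1=\frac{n^2s+\tau-1}{n-1}\ge(n+1)s=y.
\]
By~\eqref{eq:m2}, \eqref{eq:rows}, and $F\ge\lambda-1$,
\[
4m_2\ge(\lambda-1)^2-2\lambda-O(1/n)=(\lambda-2)^2-3-O(1/n).
\]
Therefore $\Phi_f(\Sigma)\ge y-3/k^2-O(k^{-3})$. As $y=(k+2)s=1+O(1/k)$, this is at least $(1-3/k^2-O(k^{-3}))(k+2)s$.
\end{proof}

\section{Approximation guarantee}

\begin{theorem}\label{thm:main}
Boolean Max $k$-CSP has randomized polynomial-time algorithms with the following approximation ratios:
\begin{enumerate}
\item $(k+1)/2^k$, for every $k\ge3$;
\item a constant strictly larger than $(k+1)/2^k$, for every even $k\ge4$;
\item $\big(k+2-3/k-O(k^{-2})\big)/2^k$, for even $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that a rounding satisfies each clause $C$ with probability at least $\alpha\|z_C\|^2$. Then the expected number of satisfied clauses is at least $\alpha\cdot SDP\ge\alpha\cdot OPT$. By~\eqref{eq:Phi}, the first statement follows from Claim~\ref{claim:mixed} and the third from Claim~\ref{claim:linear}.

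For the second, consider all pairs $(\Sigma,s)$ of a correlation matrix and a number in $[0,1]$ that satisfy~\eqref{eq:feasible}. They form a compact set. For even $k$ this set does not contain $(I,1/n)$, which has $\tau=0$. So the inequality of Claim~\ref{claim:mixed} is strict on the whole set. Its left side is continuous and is at least $1-\pi/n>0$. Hence the ratio of the right side to the left side has a maximum smaller than $1$.
\end{proof}

\section{Hardness for even \texorpdfstring{$k$}{k}}

We use Raghavendra's theorem~\cite{Raghavendra}, which turns integrality gaps into hardness results. Consider an instance over a finite alphabet whose clause weights sum to $1$. A \emph{basic SDP solution} consists of a unit vector $v_0$, vectors $u_i$ with $\sum_iu_i=v_0$ for each variable $x_u$, and a distribution $\mu_C$ on the assignments to $\supp(C)$ for each clause $C$. They must satisfy $\langle u_i,u'_j\rangle=\Pr_{\mu_C}(x_u=i,\,x_{u'}=j)$ for all $u,u'\in\supp(C)$. The value of the solution is the weighted average of $\Pr_{\mu_C}(C\text{ is satisfied})$. In the Boolean case it is enough to give unit vectors $v_u$ with $\Exp_{\mu_C}x_u=\langle v_0,v_u\rangle$ and $\Exp_{\mu_C}x_ux_{u'}=\langle v_u,v_{u'}\rangle$, and to set $u_{\pm1}=(v_0\pm v_u)/2$.

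\begin{theorem}[Raghavendra]\label{thm:rag}
Suppose that an instance of Max $k$-CSP has optimum $OPT$ and a basic SDP solution of value $c>0$. Then, for every $\varepsilon>0$, it is UG-hard to approximate Max $k$-CSP over the same alphabet within $OPT/c+\varepsilon$.
\end{theorem}

\subsection{The gap instances}

Let $k\ge4$ be even. For $x\in\{\pm1\}^k$ write $S=\sum_ix_i$. Call a distribution $\mu$ on $\{\pm1\}^k$ \emph{tight} if $\Exp x_i=0$ for all $i$, $|\Exp x_ix_j|<1$ for $i\ne j$, and $S$ takes only the values $-2$, $0$, and $k$. Let $\Sigma_\mu$ be its correlation matrix, and let $m(\mu)=\sum_{i<j}\Exp x_ix_j$. Computing $\Exp\,S(S+2)$ in two ways gives
\begin{equation}\label{eq:tight}
\mu(\one)=\frac{1+2m(\mu)/k}{k+2}.
\end{equation}

We extend the definition of $\Phi_f(\Sigma)$ to $k\times k$ matrices $\Sigma$ and odd measurable functions $f:\R^D\to[-1,1]$. Now $\xi_1,\dots,\xi_k$ are jointly Gaussian centered vectors in $\R^D$ with $\Exp\,\xi_i\xi_j^\top=\Sigma_{ij}I$. A supremum over $f$ is always taken over all such functions and all $D$. The next construction is a standard one, in the style of Feige and Schechtman~\cite{FS}.

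\begin{claim}\label{claim:gap}
Let $\mu$ be drawn at random, with any probabilities, from a finite list of tight distributions. Then, for every $\varepsilon>0$, it is UG-hard to approximate Boolean Max $k$-CSP within
\[
\frac{k+2}{2^k}\cdot\frac{\sup_f\Exp_\mu\Phi_f(\Sigma_\mu)}{1+\frac2k\,\Exp_\mu m(\mu)}+\varepsilon.
\]
\end{claim}

\begin{proof}
Take $\eta>0$ small and then $D$ large. Partition the unit sphere of $\R^D$, up to a null set, into finitely many antipodal pairs of cells of diameter at most $\eta/(4k^2)$. Each pair is a variable, and its two cells are the two literals. Choose a point $p(X)$ in each cell $X$, with $p(-X)=-p(X)$.

To generate a clause, draw $\mu$ and then $\xi_1,\dots,\xi_k$ with correlations $\Sigma_\mu$. Take the conjunction of the cells $X_i$ that contain the points $\xi_i/\|\xi_i\|$. Let $d_{ij}=\langle p(X_i),p(X_j)\rangle-(\Sigma_\mu)_{ij}$. By the law of large numbers, with probability at least $1-\eta$ we have $|d_{ij}|\le\eta/k^2$ for all $i,j$. We condition on this event, which for small $\eta$ also makes the $k$ variables distinct. An assignment defines an odd function $f:\R^D\to\{\pm1\}$ almost everywhere, so
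\[
OPT\le\frac{2^{-k}}{1-\eta}\,\sup_f\Exp_\mu\Phi_f(\Sigma_\mu).
\]

Give the literals $\pm X$ of a variable the vectors $\pm(\sqrt{1-\eta}\,p(X)+\sqrt\eta\,e_X)$, where $e_X$ is a unit vector in a new orthogonal direction. Let $v_0$ be orthogonal to all these vectors. Give the literals of a clause the distribution
\[
x\mapsto(1-\eta)\mu(x)+2^{-k}\Big(\eta+(1-\eta)\sum_{i<j}d_{ij}x_ix_j\Big).
\]
The second summand is nonnegative. The means are zero, and the correlations are $(1-\eta)\langle p(X_i),p(X_j)\rangle$. So this is a basic SDP solution of value at least $(1-\eta)(\Exp_\mu\,\mu(\one)-\eta)$. Now apply~\eqref{eq:tight} and Theorem~\ref{thm:rag}.
\end{proof}

A single tight distribution with $\Sigma_\mu=I$ recovers the bound of~\cite{DeMossel}. We construct two other families.

\begin{claim}\label{claim:pair}
For every even $k\ge4$ and $|\rho|\le1/6$, there is a tight distribution with $\Exp x_1x_2=\rho$ in which all other pairs are uncorrelated.
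\end{claim}

\begin{proof}
Let $a=1/(k+2)$. Let $S$ equal $-2$, $0$, $k$ with probabilities $ka/2$, $1/2$, $a$, and choose $x$ uniformly given $S$. Then $\Exp S=0$ and $\Exp S^2=k$, so all means and correlations vanish. Put $T=x_1+x_2$. Change the law of $(S,T)$ by adding $\rho$ times the following signed measure, and keep $x$ uniform given $(S,T)$:
\[
\begin{array}{c|cccccc}
(S,T)&(-2,-2)&(-2,0)&(0,-2)&(0,0)&(0,2)&(k,2)\\\hline
\text{mass}&1/2-a&2a-1/2&a-1/4&-2a&1/4-2a/k&2a/k
\end{array}
\]
Initially $\Pr(S=-2)\ge1/3$, and given $S=-2$, each of $T=-2,0$ has probability at least $1/4$. Given $S=0$, each value of $T$ has probability at least $1/6$. So the first five cells start with probability at least $1/12$, and the last starts with probability $a$. All probabilities therefore stay nonnegative.

The change preserves the total mass, $\Exp S$, and $\Exp T$. It adds $2\rho$ to each of $\Exp S^2$, $\Exp ST$, and $\Exp T^2$. Thus $\Exp T^2=2+2\rho$, $\Exp\,T(S-T)=0$, and $\Exp(S-T)^2=k-2$. The claim follows by symmetry within $\{1,2\}$ and within $\{3,\dots,k\}$.
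\end{proof}

The second family realizes the worst case $\lambda\approx2$ of Claim~\ref{claim:linear}.

\begin{claim}\label{claim:spike}
Let $k$ be even and sufficiently large, and let $0\le m\le k^{-1/2}$. There is a tight distribution $\mu$ with $m(\mu)=m$ and
\[
\Sigma_\mu=(1-\delta)I+\Gamma,\qquad\Gamma=\frac Pk\chi\chi^\top+\frac\beta k\left(I-\frac Jk\right).
\]
Here $\chi\in\{\pm1\}^k$, and $\delta=O(1/k)$ is the common diagonal entry of $\Gamma$. The numbers $P$, $\beta$, and $L=\sum_i\chi_i$ satisfy
\[
P=1+O(k^{-1/2}),\qquad\beta=1+O(k^{-1/2}),\qquad P^2L^2/k=1+P+O(1/k).
\]
\end{claim}

\begin{proof}
Let $L$ be an even integer closest to $\sqrt{2k}$, and fix $\chi$ with this sum. For an absolute constant $c_0$ chosen below, define $P>0$ and $\beta$ by
\[
P^2L^2=k(1+P)-c_0,\qquad\beta(1-1/k)=P(L^2/k-1)-2m.
\]
Since $L^2/k=2+O(k^{-1/2})$, the three estimates hold. The target matrix $\Sigma=(1-\delta)I+\Gamma$ satisfies
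\begin{equation}\label{eq:moments}
\one^\top\Sigma\one=k+2m,\qquad\one^\top\Sigma\chi=L(1+P)+O(L/k),\qquad\chi^\top\Sigma\chi=k(1+P)+O(1).
\end{equation}
Here and in the rest of the proof, the implicit constants do not depend on $c_0$ once $k$ is so large that $P,\beta\in[1/2,2]$.

Put $U=\sum_i\chi_ix_i$. We choose a law for $(S,U)$ and let $x$ be uniform given $(S,U)$. By symmetry within the two level sets of $\chi$, it suffices that $\Exp S=\Exp U=0$ and that $\Exp S^2$, $\Exp SU$, $\Exp U^2$ equal the three quantities in~\eqref{eq:moments}.

Let $s=(1+2m/k)/(k+2)$. Let $S$ equal $k$, $-2$, $0$ with probabilities $s$, $sk/2$, $1-s-sk/2$. Then $\Exp S=0$ and $\Exp S^2=k+2m$, and the last two probabilities are $1/2+O(1/k)$. When $S=k$ we have $U=L$. The conditions on $\Exp SU$ and $\Exp U$ are now linear equations for the two other conditional means. Their solution satisfies
\[
\Exp[U\mid S=-2]=-PL+O(L/k),\qquad\Exp[U\mid S=0]=PL+O(L/k).
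\]
If both conditional variances equal $\nu$, then $\Exp U^2=P^2L^2+(1-s)\nu+O(1)$. So the condition on $\Exp U^2$ determines $\nu$, with $(1-s)\nu=c_0+O(1)$. Fix $c_0$ large enough that $\nu\ge4$.

It remains to realize these conditional moments. Given $S\in\{-2,0\}$, the possible values of $U$ include all terms in $[-k/2,k/2]$ of an arithmetic progression with difference $4$. A prescribed mean of size $O(\sqrt k)$ is attained with variance at most $4$ using two adjacent terms, and with variance $\Omega(k^2)$ using the two extreme terms. A mixture of these two laws has variance exactly $\nu$.
\end{proof}

\subsection{The value of an assignment}

Let $f=\sum_{j\text{ odd}}f_j$ be the Hermite decomposition of an odd function $f:\R^D\to[-1,1]$, and let $W_j=\Exp f_j^2$. Then $\sum_jW_j\le1$, and $\Exp f(\xi)f(\xi')=\sum_jW_j\rho^j$ for $\rho$-correlated standard Gaussian vectors $\xi,\xi'$. See~\cite[Chapter~11]{ODonnell} for these facts and for Gaussian hypercontractivity. Put
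\[
W=W_1,\qquad B=\sum_{j\ge3}6^{-j}W_j.
\]

\begin{claim}\label{claim:sound}
There is an absolute constant $c_1$ such that, for all sufficiently large even $k$, every distribution $\mu$ from Claim~\ref{claim:spike}, and every $f$,
\[
\Phi_f(\Sigma_\mu)\le1+mW-W^2\max\left\{\frac1{10},\ \frac34-c_1\left(W+\frac1k\right)\right\}+\frac{c_1B}k.
\]
\end{claim}

\begin{proof}
No constant in this proof depends on $D$ or $f$. Let $g_0,g_1,\dots,g_k$ and $g'$ be independent standard Gaussian vectors in $\R^D$. Define
\[
\zeta_i=\sqrt{\frac Pk}\,\chi_ig_0+\sqrt{\frac\beta k}\Big(g_i-\frac1k\sum_{j=1}^kg_j\Big),\qquad \tilde f(x)=\Exp f\big(x+\sqrt{1-\delta}\,g'\big).
\]
The vectors $\zeta_i$ have covariances $\Gamma$. Adding independent noise of variance $1-\delta$ to each of them produces the vectors $\xi_i$. Hence $\Phi_f(\Sigma_\mu)=\Exp\prod_i(1+\tilde f(\zeta_i))$.

\smallskip
\emph{Moment bounds.}
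Let $H=\sum_i\tilde f(\zeta_i)$. The function $\tilde f$ is odd. It is also $2$-Lipschitz, since it smooths a function bounded by $1$ with Gaussian noise of variance at least $1/4$. So for fixed $g_0$, the sum $H$ is a $2\sqrt\beta$-Lipschitz function of $(g_1,\dots,g_k)$. Moreover, $\Exp[H\mid g_0]=L\bar f(\sqrt{P/k}\,g_0)$, where $\bar f$ is a further Gaussian smoothing of $\tilde f$ and is again odd and $2$-Lipschitz. This conditional mean is centered and $O(1)$-Lipschitz in $g_0$. Applying Gaussian concentration twice gives $\Exp e^{2H}=O(1)$.

Write $\tilde f(\zeta_i)=\ell_i+r_i$, where
\[
\ell_i=f_1(\zeta_i),\qquad r_i=\sum_{j\ge3}\delta^{j/2}f_j(\zeta_i/\sqrt\delta).
\]
The vector $(\ell_i)$ has law $\calN(0,W\Gamma)$. Each $r_i$ is orthogonal to all polynomials of degree at most two in $g_0,\dots,g_k$. Let $\Lambda=\sum_i\ell_i$ and $N=(\sum_i\ell_i^2)^{1/2}$, and note that $\Var\Lambda=WPL^2/k=O(W)$. For each fixed $p\ge2$, the $L^p$ norms satisfy
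\[
\|\ell_i\|_p=O(\sqrt{W/k}),\qquad\|\Lambda\|_p+\|N\|_p=O(\sqrt W),\qquad\|r_i\|_p^2\le\sum_{j\ge3}((p-1)\delta)^jW_j=O(B/k^3).
\]
The last bound is hypercontractivity.

\smallskip
\emph{Reduction to the linear part.}
For $|x|\le1$ we have $1+x\le\exp(x-x^2/2+x^3/3)\le e^x$. Applying this to $x=\ell_i+r_i$ gives $\Phi_f(\Sigma_\mu)\le\Exp e^{X+R}$ and $X+R\le H$. Here $X=\Lambda-N^2/2$, and $R=R_1+R_2+R_3$ with
\[
R_1=\frac13\sum_i\ell_i^3,\qquad R_2=\sum_ir_i(1-\ell_i+\ell_i^2),\qquad R_3=\sum_ir_i^2\left(\ell_i+\frac{r_i}3-\frac12\right).
\]
Their $L^4$ norms are $O(\sqrt{W^3/k})$, $O(\sqrt{B/k})$, and $O(B/k^2)$, respectively. By Taylor's theorem, $e^{X+R}\le e^X+Re^X+R^2(e^\Lambda+e^H)$. By Cauchy--Schwarz, the last term has expectation $O((W^3+B)/k)$, and $\Exp R_3e^X=O(B/k^2)$.

For $R_1$, we use $\|e^X-1-\Lambda\|_2=O(W)$ and the Gaussian moment identity $\Exp R_1(1+\Lambda)=\delta W\Var\Lambda$. They give
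\[
\Exp R_1e^X=O\big(W^2/k+W^{5/2}/\sqrt k\big).
\]

For $R_2$, expand $t\mapsto e^{t\Lambda-t^2N^2/2}(1-t\ell_i+t^2\ell_i^2)$ to second order at $t=0$. On $[0,1]$, its third derivative is bounded by $e^{|\Lambda|}$ times a fixed polynomial in $|\Lambda|$ and $N$ with no terms of degree below three. So $e^X(1-\ell_i+\ell_i^2)$ is within $O(W^{3/2})$ in $L^2$ of a quadratic polynomial in $\ell_1,\dots,\ell_k$. That polynomial is orthogonal to $r_i$, and therefore
\[
\Exp R_2e^X=O\big(W^{3/2}\sqrt{B/k}\big).
\]
Adding these estimates and using the AM--GM inequality,
\begin{equation}\label{eq:reduce}
\Phi_f(\Sigma_\mu)\le\Exp e^X+\frac{W^3}{100}+O\left(\frac{W^2+B}k\right).
\end{equation}

\smallskip
\emph{The linear part.}
Completing the square in the Gaussian integral gives
\[
\Exp e^X=\det(I+W\Gamma)^{-1/2}\exp\left(\frac W2\one^\top\Gamma(I+W\Gamma)^{-1}\one\right).
\]
Apply $\log(1+x)\ge x-x^2/2$ and $x/(1+x)=x-x^2/(1+x)$ to the eigenvalues of $W\Gamma$. Since $\one^\top\Gamma\one-\tr\Gamma=2m$, we obtain
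\[
\log\Exp e^X\le mW-\theta W^2,\qquad\text{where }\ \theta=\frac{\|\Gamma\one\|^2}{2(1+W\|\Gamma\|_{\mathrm{op}})}-\frac{\|\Gamma\|_{\mathrm F}^2}4.
\]
By Claim~\ref{claim:spike},
\[
\|\Gamma\one\|^2=P^2L^2/k=1+P+O(1/k),\qquad\|\Gamma\|_{\mathrm F}^2=P^2+O(1/k),\qquad\|\Gamma\|_{\mathrm{op}}=P+O(1/k).
\]
As $W\le1$, we have $1/5\le\theta\le1$ for large $k$. Also $(1+P)/2-P^2/4=3/4-(P-1)^2/4$, so $\theta=3/4+O(W+1/k)$. Finally, since $m^2\le1/k$,
\[
\Exp e^X\le e^{mW}+e^{-\theta W^2}-1\le1+mW+\frac{W^2}k-\theta W^2+\frac{\theta^2W^4}2.
\]
Substitute this into~\eqref{eq:reduce}. The coefficient of $-W^2$ becomes $\theta-\theta^2W^2/2-W/100-O(1/k)$. It is at least $1/10$, and it is also at least $3/4-O(W+1/k)$.
\end{proof}

\begin{theorem}\label{thm:hard}
For every even $k\ge4$, it is UG-hard to approximate Boolean Max $k$-CSP within some constant strictly smaller than $(k+2)/2^k$. As $k\to\infty$, this constant can be taken to be $\big(k+2-3/k+O(k^{-2})\big)/2^k$.
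\end{theorem}

\begin{proof}
Let $\rho=1/12$ and $0<\eta<\rho$. Average two distributions from Claim~\ref{claim:pair}, one for the pair $\{1,2\}$ and one for the pair $\{3,4\}$. This gives a tight $\mu$ whose only nonzero correlations are $\Exp x_1x_2=\rho$ and $\Exp x_3x_4=-(\rho-\eta)$. Thus $m(\mu)=\eta$. Put $a=\sum_jW_j\rho^j$ and $d=a-\sum_jW_j(\rho-\eta)^j$. By Cauchy--Schwarz,
\[
0\le d\le\eta\sum_jjW_j\rho^{j-1}\le\eta\sqrt a\,\Big(\sum_jj^2\rho^{j-2}W_j\Big)^{1/2}\le\eta\sqrt{12a}.
\]
Hence, uniformly in $f$,
\[
\Phi_f(\Sigma_\mu)=(1+a)(1-a+d)\le1-a^2+7\eta\sqrt a\le1+O(\eta^{4/3}).
\]
For small $\eta$ this bound is less than $1+2\eta/k$, and Claim~\ref{claim:gap} proves the first statement.

Now let $k$ be large and put $\omega=c_1/k$. With probability $\omega$, let $\mu$ be the distribution of Claim~\ref{claim:pair} with correlation $-1/6$. For it, $\Phi_f(\Sigma_\mu)=1-W/6-B$. Otherwise, let $\mu$ be the distribution of Claim~\ref{claim:spike}, with $m=O(1/k)$ chosen so that
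\[
\Exp_\mu m(\mu)=(1-\omega)m-\frac\omega6=\frac3k.
\]
The term $-\omega B$ absorbs the last term in Claim~\ref{claim:sound}, so
\[
\Exp_\mu\Phi_f(\Sigma_\mu)\le1+\frac{3W}k-(1-\omega)W^2\max\left\{\frac1{10},\ \frac34-c_1\left(W+\frac1k\right)\right\}.
\]
If $W\ge60/k$, the right side is at most $1$. Otherwise, it is at most
\[
1+\frac{3W}k-\frac34W^2+O(k^{-3})\le1+\frac3{k^2}+O(k^{-3}).
\]
By Claim~\ref{claim:gap}, it is UG-hard to approximate within
\[
\frac{k+2}{2^k}\cdot\frac{1+3/k^2+O(k^{-3})}{1+6/k^2}=\frac{k+2-3/k+O(k^{-2})}{2^k}.\qedhere
\]
\end{proof}

\section{Larger alphabets}

Linear rounding also gives the optimal leading constant for every fixed alphabet. In this section, implicit constants depend on $q$, and $k$ is sufficiently large.

\begin{theorem}\label{thm:q}
For every fixed $q\ge2$, Max $k$-CSP over an alphabet of size $q$ has a randomized polynomial-time $((q-1)k-O(1))/q^k$ approximation algorithm. It is UG-hard to approximate within $((q-1)k+O(1))/q^k$.
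\end{theorem}

\begin{proof}
Split the constraints into clauses as before. We use the SDP of~\cite{MM} with an added unit vector $v_0$. Each variable $x_u$ has pairwise orthogonal vectors $u_1,\dots,u_q$ with sum $v_0$. For $u\in\supp(C)$, the product $\langle u_i,z_C\rangle$ equals $\|z_C\|^2$ if $C$ requires $x_u=i$, and $0$ otherwise. The objective is $\sum_C\|z_C\|^2$. For a standard Gaussian vector $g$ and $w=2/k$, define
\[
\bar u_i=\frac{qu_i-v_0}{\sqrt{q-1}},\qquad Y_{u,i}=\sqrt w\,\langle\bar u_i,g\rangle+\frac w2\big(\|\bar u_i\|^2-1\big).
\]
We have $\sum_i\bar u_i=0$ and $\sum_i\|\bar u_i\|^2=q$, so $\sum_iY_{u,i}=0$. Given $g$, round the variables independently. If $\max_i|Y_{u,i}|\le1/2$, set $x_u=i$ with probability $(1+Y_{u,i})/q$. Otherwise, choose $x_u$ uniformly.

Consider a clause $C$ with $s=\|z_C\|^2>0$. Let $t=(q-1)ks$ and $a=\min\{t,\log^2k\}$. Shift $g$ by $h=\sqrt w\,az_C/(s\sqrt{q-1})$, for which $\|h\|^2/2=a^2/t\le a$. For $u\in\supp(C)$, the shift adds $wa$ to $Y_{u,i}$ if $i$ is the required value, and $-wa/(q-1)$ otherwise. So the uniform choice is used with probability $e^{-\Omega(k)}$. For the required value, the shifted $Y_{u,i}$ has mean $w(a-1/2)+w\|\bar u_i\|^2/2$ and variance $w\|\bar u_i\|^2$. Expanding the logarithm to third order gives
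\[
\Exp_{g\sim\calN(h,I)}\log\big(q\Pr(x_u=i\mid g)\big)=w(a-1/2)+O\big(w^2(1+a^2)\big).
\]
Jensen's inequality, used as in~\eqref{eq:jensen}, now yields
\[
q^k\Pr(C\text{ is satisfied})\ge\exp\big(a-1-O((1+a^2)/k)\big).
\]
If $t\le4$, this is at least $(1-O(1/k))t$, because $e^{t-1}\ge t$. If $4<t\le\log^2k$, it is at least $t$, because $e^{t-1}\ge2t$. If $t>\log^2k$, it exceeds $(q-1)k\ge t$. Summing over the clauses proves the first statement.

For hardness we use pairwise independence, as in~\cite{AM,DeMossel}, with a distribution of the kind studied in~\cite{BGP}. For $s\in[0,1/q]$, let $N=k$ with probability $s$. Otherwise let $N$ take two consecutive integer values, with probabilities such that $\Exp N=k/q$. The variance of $N$ is continuous in $s$ and is within $1/4$ of $\frac s{1-s}(k-k/q)^2$. Hence $\Var N=k(q-1)/q^2$ for some $s$ with $1/s=(q-1)k+O(1)$. Set $N$ uniformly chosen coordinates to $1$, and choose the others independently and uniformly from $\{2,\dots,q\}$. The resulting distribution on $[q]^k$ is pairwise independent, has uniform marginals, and gives mass at least $s$ to $(1,\dots,1)$.

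Take the instance that consists of all $q^k$ clauses on $k$ variables, with equal weights. Its optimum is $q^{-k}$. Give each clause the distribution above, with the values relabeled so that $(1,\dots,1)$ becomes its satisfying assignment. Let $u_i$ be the indicator of $x_u=i$ in $L^2$ of the uniform measure on $[q]^k$. This is a basic SDP solution of value at least $s$, and Theorem~\ref{thm:rag} completes the proof.
\end{proof}

\end{document}
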